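\documentclass[a4paper]{amsart}
\usepackage{hyperref,fullpage,amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\Gra}{\mathsf{Gra}}
\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\Mfld}{\mathsf{Mfld}}
\newcommand{\Disk}{\mathsf{Disk}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bU}{\mathbf{U}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
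\title{Rational factorization homology of 3-manifolds and finite type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much the rational chains on configuration spaces, with the actions of the little disks and of the boundary, know about a homology handlebody or a homology 3-sphere. Two such manifolds have equivalent rational factorization homology if and only if they have the same rational finite type invariants.
\end{abstract}
\maketitle

\section{Introduction}
The little 3-disks operad $E_3$ acts on the configuration spaces of a framed 3-manifold $M$, by replacing a point with a small cluster of points. If $M$ has boundary $\Sigma$, there is a second action, which feeds in configurations from a collar. Both actions are recorded by the spaces of framed embeddings into $M$, fixing $\Sigma$, of the manifolds
\[
 U_j=\big(\Sigma\times[0,1)\big)\sqcup\big(\{1,\dots,j\}\times\R^3\big).
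\]
Taking rational chains, we obtain a presheaf $F_M$ on the category of the $U_j$, with
\[
 F_M(U_j)=C_*(\Emb(U_j,M);\Q)\simeq C_*(\Conf_j(M);\Q).
\]
This presheaf is the universal case of rational factorization homology \cite{AF,KK}. One has $F_M\simeq F_{M'}$ exactly when $\int_MA\simeq\int_{M'}A$ as modules over $\int_{\Sigma\times\R}A$, for every $E_3$-algebra $A$ in every $\Q$-linear presentably symmetric monoidal $\infty$-category. Boundary conditions, such as those given by Swiss Cheese algebras, enter by a further tensor product over $\int_{\Sigma\times \R}A$.

Computing these invariants is one motivation for Willwacher's graph models of the Swiss Cheese operads \cite{WSC}, and for the models of configuration spaces in \cite{CW,CILW}. The latter depend on a partition function, which is a series of Feynman integrals over $M$. The constructions do not say how much of this series can be recovered from $F_M$, which retains neither the integrals nor the product of differential forms. For example, all homology spheres have configuration spaces with the same homology.

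The goal of this paper is to identify the information in $F_M$ for the manifolds on which the theory of finite type invariants is built. A \emph{homology handlebody} is a compact oriented 3-manifold $X$ with the integral homology of a handlebody. Its \emph{Lagrangian} is the kernel of $H_1(\partial X;\Z)\to H_1(X;\Z)$. Examples are homology balls, exteriors of knots and string links in them, and homology cylinders over surfaces with boundary. We give these manifolds their canonical framings, which are recalled in section \ref{sec:handlebodies}. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ and $X'$ be homology handlebodies with the same boundary and the same Lagrangian. Then $F_X\simeq F_{X'}$ if and only if all $\Q$-valued finite type invariants, in the sense of Goussarov and Habiro, agree on $X$ and $X'$.
\end{thm}

There is also a version for closed manifolds.

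\begin{thm}\label{thm:closed}
Let $M$ and $M'$ be integral homology 3-spheres with their canonical framings. Then $F_M\simeq F_{M'}$ if and only if all $\Q$-valued finite type invariants agree on $M$ and $M'$.
\end{thm}

By \cite{Le}, the last condition says that $M$ and $M'$ have the same LMO invariant. In genus one we obtain a description of the Kontsevich integral in terms of the algebraic topology of the knot complement.

\begin{cor}\label{cor:knots}
Let $X$ and $X'$ be the exteriors of two oriented knots in $S^3$, with boundaries identified by the meridians and longitudes. Then $F_X\simeq F_{X'}$ if and only if the two knots have the same rational Vassiliev invariants. In particular, $F_X$ determines the colored Jones polynomials.
\end{cor}

The proof has two parts. We must show (i) that $F_M$ contains only finite type information, and (ii) that it contains all of it. The main step in (i) applies to arbitrary 3-manifolds. Write $F\simeq_kF'$ if two presheaves are equivalent after restriction to $U_0,\dots,U_k$, and put
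\[
 L(k)=k(3k+1)^2 .
\]
Recall that $Y_n$-equivalence is generated by the following move: cut out a handlebody from the interior, and glue it back by an element of the $n$-th term of the lower central series of the Torelli group of its boundary.

\begin{thm}\label{thm:finite}
Let $M$ be a compact framed 3-manifold, let $k\geq1$, and let $M'$ be $Y_{L(k)}$-equivalent to $M$. Then $M'$ has a framing, equal to the given one along the boundary, such that $F_M\simeq_kF_{M'}$.
\end{thm}

For (ii) we show that the fundamental chains and the propagator used in the Feynman integrals are both determined by $F_M$, for reasons of degree.

Let us indicate the closest earlier work. The integrals for homology spheres are due to Kontsevich \cite{Kon}. Their universality is due to Kuperberg and Thurston \cite{KT}, see also Lescop \cite{Lescop}, and section \ref{sec:partition} is a linear version of their construction. The real model of \cite{CW} is determined by its partition function, which is close to the ``if'' part of Theorem \ref{thm:closed}. Willwacher \cite{WObs} describes Hopf models of configuration spaces by Maurer--Cartan elements in graph complexes. The computation behind Lemma \ref{lem:propagator} is a relative form of his ``configuration space type'' property. Chen \cite{Chen} recovers Kontsevich's classes from the topology of configuration space bundles, and Krannich, Kupers and Mezher \cite{KKM} study which exotic spheres are distinguished by the space-valued presheaves. Homotopy invariance of parts of the linear structure is proved by Malin \cite{Malin}.

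For knots, Voli\'c \cite{Volic} proved that Vassiliev invariants factor through the linearized embedding tower. Section \ref{sec:links} proves the statement of this kind that we need for string links, using a degree argument of Lambrechts and Voli\'c \cite{LV} and strands with distinct directions as in \cite{KMV}. Costello, Francis and Gwilliam \cite{CFG} express the Reshetikhin--Turaev link invariants as traces in factorization homology. The nilpotence argument in section \ref{sec:cylinders} is a linear analogue of one by Dror and Zabrodsky \cite{DZ}.

Section \ref{sec:notation} fixes notation and states the results that we quote. Section \ref{sec:cylinders} carries out step (i). Sections \ref{sec:partition} to \ref{sec:proof} carry out step (ii). In section \ref{sec:application} we deduce Theorem \ref{thm:closed} and Corollary \ref{cor:knots}.

\section{Notation}\label{sec:notation}
Chains have rational coefficients unless we say otherwise, and differentials have degree $-1$. Categories are $\infty$-categories, and all limits, colimits and mapping complexes are derived.

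\subsection{Framed manifolds and gluing}
A framing of a closed surface $\Sigma$ is a trivialization of $T\Sigma\oplus\R$. Let $\Mfld_\Sigma$ be the category of framed 3-manifolds, not necessarily compact, with framed boundary $\Sigma$. A morphism is an embedding that is the identity near $\Sigma$, together with a homotopy relative to $\Sigma$ between the two framings of the source. We write $\Emb(-,-)$ for the mapping spaces and $\Disk_\Sigma$ for the full subcategory on the $U_j$. The collar $U_0$ is an initial object, and $\Emb(U_j,M)\simeq\Conf_j(M\setminus\Sigma)$.

For $1\leq k\leq\infty$, let $\cD^k_\Sigma$ be the category of presheaves of chain complexes on the $U_j$ with $j\leq k$. We call a morphism $F_M\to F_{M'}$ \emph{unital} if it is the identity on $H_0(F_M(U_0))=\Q$. By the Yoneda lemma, this means that it commutes up to homotopy with the canonical maps from $F_{U_0}$. Every equivalence can be rescaled to a unital one.

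Let $\cU_k(M)$ be the poset of open neighborhoods of $\Sigma$ in $M$ that are isomorphic to some $U_j$ with $j\leq k$. Those which contain a given set of at most $k$ points form a cofiltered poset. Hence the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lurie} gives
\begin{equation}\label{equ:descent}
 F_M\simeq\colim_{U\in\cU_k(M)}F_U\qquad\text{in }\cD^k_\Sigma .
\end{equation}
For a framed cobordism $V$ from $\Sigma$ to $\Sigma'$, let $T_V\colon\cD^k_\Sigma\to\cD^k_{\Sigma'}$ be the $\Q$-linear colimit preserving extension of $U\mapsto F_{U\cup V}$. The same theorem gives $\colim_UF_{U\cup V}\simeq F_{M\cup V}$. So, naturally in $M$,
\begin{equation}\label{equ:gluing}
 T_VF_M\simeq F_{M\cup V},\qquad T_{V'}T_V\simeq T_{V\cup V'} .
\end{equation}

Let $V$ be an oriented 3-manifold without boundary, and let $j\geq1$. The $E_2$-page of the Leray spectral sequence of $\Conf_j(V)\subset V^j$ has $j$ rows. It is a sum of tensor powers of $H^*(V)$, naturally for oriented embeddings \cite{Totaro}. We use two consequences. First, an embedding that is a homology equivalence induces homology equivalences of configuration spaces. Second, $H_*(\Conf_j(V))$ has a natural filtration with at most $j$ steps, and two embeddings that agree on $H_*(V)$ agree on the associated graded. We call it the \emph{Leray filtration}.

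\subsection{Compactified configuration spaces}
Let $\FM$ be the Fulton--MacPherson operad of $\R^3$, with $\FM(\emptyset)$ a point. For $j\geq 0$ put $j_+=\{*,1,\dots,j\}$. Let $\cC$ be the topological category with objects $j\geq0$ and morphisms
\[
 \cC(j,l)=\coprod_{f\colon j_+\to l_+}\ \prod_{a\in l_+}\FM(f^{-1}(a)),
\]
where $f$ runs over the pointed maps. Its presheaves are the infinitesimal $\FM$-bimodules. A morphism $(c_a)$ acts on an element $x$ of arity $l$ by inserting $c_a$ at the point $a$ of $x$, and then inserting the result at the point $*$ of $c_*$. The homotopy category of $\cC$ is that of finite pointed sets.

Give $S^2=\partial D^3$ the framing induced from $\R^3$. To $M\in\Mfld_{S^2}$ we attach the end $\R^3\setminus D^3$. Let $\FM_M(j)$ be the configuration space of the resulting manifold, with the usual strata added for points that collide or escape through this end \cite{Lescop}. It is a smooth manifold with corners, compact if $M$ is. Its codimension one faces are
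\begin{equation}\label{equ:faces}
 \FM_M(j/A)\times\FM(A)\quad(|A|\geq2),\qquad \FM(A\sqcup *)\times\FM_M(j\setminus A)\quad(|A|\geq1),
\end{equation}
where the points in $A\subset\{1,\dots,j\}$ collide, respectively escape. The framing is used to identify the first kind of face. The face inclusions and the forgetful maps make $\FM_M$ a presheaf on $\cC$. Forgetting position and scale gives an equivalence of presheaves $\FM_{D^3}\to\FM$, cf.\ \cite{DT}.

The construction is functorial in families of framing preserving embeddings, so it defines a functor on $\Mfld_{S^2}$. The presheaf $\FM_{U_j}$ is represented by $j$, and $\FM_M(j)\simeq\Emb(U_j,M)$. Hence this functor identifies $\Disk_{S^2}$ with $\cC$, and $F_M$ with $C_*(\FM_M)$. This is the usual comparison of the two models, cf.\ \cite{AT,Turchin}, and we use it without further mention.

\subsection{Homology handlebodies}\label{sec:handlebodies}
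Choose oriented lines $\ell_1,\dots,\ell_g\subset\R^3$ that meet the interior of $D^3$, lie in distinct horizontal planes, and have pairwise non-parallel directions $v_1,\dots,v_g$. Write $D^3=H\cup_\Sigma W$, where $W$ is a regular neighborhood of $S^2$ and the lines, and $H$ is a handlebody. Let $\cH$ be the set of homology handlebodies with boundary $\Sigma$ and the Lagrangian of $H$, up to diffeomorphism relative to $\Sigma$. Any two manifolds as in Theorem \ref{thm:main} lie in $\cH$ for a suitable identification of their boundary with $\Sigma$.

For $X\in\cH$, the manifold $\hat X=X\cup W$ is a homology ball. We call $X$ \emph{classical} if $\hat X\cong D^3$. The classical elements are the exteriors of the string links with vanishing linking numbers and framings.

A \emph{homology cylinder} over a closed connected surface $S$ is a cobordism from $S$ to $S$ whose two ends induce the same isomorphism on integral homology. Write $H=P\times[0,1]$, where $P\subset\Sigma$ is a disk with $g$ holes. Stacking makes $\cH$ a monoid with unit $H$. We have $XE=X\cup C_E$, where $C_E$ is the homology cylinder over $\Sigma$ obtained from $\Sigma\times[0,1]$ by replacing $P\times[0,1]$ with $E$. Let $\cG_n$ be the quotient of $\cH$ by $Y_n$-equivalence.

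\begin{thm}[Goussarov \cite{Gou}, Habiro \cite{Habiro}, Massuyeau \cite{Mas}; see also \cite{HM}]\label{thm:GH}
\leavevmode
\begin{enumerate}
\item $\cG_n$ is a finitely generated nilpotent group. Two elements of $\cH$ agree on all rational finite type invariants of degree $<n$ if and only if their classes in $\cG_n$ differ by an element of finite order.
\item The same holds for string links modulo $C_n$-equivalence, with Vassiliev invariants of order $<n$. The exteriors of $C_{n+1}$-equivalent string links are $Y_n$-equivalent.
\item A finite index subgroup of $\ker(\cG_{n+1}\to\cG_n)$ is generated by surgeries on $H$ along connected graph claspers of degree $n$ whose leaves, if any, are meridians of the $\ell_i$.
\end{enumerate}
\end{thm}

A clasper as in (3) produces a classical element if it has a leaf. Otherwise it can be taken inside a ball, and it produces a connected sum with a homology sphere. By (2) the classical elements form a subgroup of $\cG_n$, and the homology spheres form a central subgroup. The product of these subgroups has finite index. Therefore:
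\begin{equation}\label{equ:power}
 \text{every element of $\cG_n$ has a positive power of the form $E\# M$,}
\end{equation}
with $E$ classical and $M$ a homology sphere.

A framed homology ball $M\in\Mfld_{S^2}$ has an invariant $p_1(M)$. It is the relative Pontryagin number minus three times the signature, for any cobordism from $D^3$ to $M$ relative to the boundary. It is additive under connected sum, and it identifies the homotopy classes of framings of $M$ with $4\Z$, see \cite{Lescop}.

\begin{lemma}\label{lem:framing}
\leavevmode
\begin{enumerate}
\item Up to homotopy, each $X\in\cH$ has a unique framing that extends the one on $\Sigma$ and satisfies $p_1(\hat X)=0$. We call it \emph{canonical}.
\item Each homology cylinder $C$ over a framed surface $S$ has a framing extending those of its ends. Inserting the framed cylinder $C$ along a copy of $S$ in a framed homology ball changes $p_1$ by a number $p(C)$ that depends only on $C$.
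\end{enumerate}
\end{lemma}
\begin{proof}
Since $\pi_2(SO(3))=0$, a framing extends from the boundary if its spin structure does. This holds when the associated quadratic form vanishes on the Lagrangian. In the two cases the Lagrangian is that of $H$, respectively $S\times[0,1]$, so extensions exist. As $H^1(X,\partial X;\Z/2)=0$, any two extensions over $X$ differ by an element of $\pi_3(SO(3))$. This proves (1).

For (2), choose a cobordism $Z$ from $S\times[0,1]$ to $C$ relative to the boundary, and extend it by a product over the rest of the ball. The Pontryagin number of the result is that of $Z$. So is its signature, because two of the three Lagrangians in Wall's non-additivity formula coincide.
\end{proof}

Elements of $\cH$ always carry their canonical framing. We frame $C_E$ so that $p(C_E)=0$, by changing the framing in a ball if necessary. Then $T_{C_E}F_X\simeq F_{XE}$ for all $X,E\in\cH$.

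\section{The action of homology cylinders}\label{sec:cylinders}
Fix a closed connected framed surface $S$ and a finite $k\geq1$. Let $\cA$ be a minimal $A_\infty$-model of the dg category with objects $U_0,\dots,U_k\in\Disk_S$ and morphisms $C_*(\Emb(U_i,U_j))$. We use homologically unital $A_\infty$-categories, functors and modules, as in \cite[Chapter I]{Seidel}. Then $\cD^k_S$ is the category of $\cA$-modules. The morphism spaces $H_*(\Conf_i(U_j\setminus S))$ of $\cA$ are finite dimensional and lie in degrees $0,\dots,3k$.

Let $\bU$ be the group of $A_\infty$-automorphisms of $\cA$ that fix the objects, and whose linear part is the identity on the associated graded of the Leray filtration.

\begin{lemma}\label{lem:nilpotent}
The $L(k)$-th term of the lower central series of $\bU$ is trivial. For $\alpha\in\bU$, the components of $\alpha^m$ are polynomial in $m\in\Z$.
\end{lemma}
\begin{proof}
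An automorphism is given by degree zero maps $(s\cA)^{\otimes r}\to s\cA$, and the suspension $s\cA$ lies in degrees $1,\dots,3k+1$. So $\bU$ acts faithfully on the part of degree $\leq3k+1$ of the bar construction $\bigoplus_{r\geq1}(s\cA)^{\otimes r}$. This part is finite dimensional and involves only $r\leq3k+1$. Filter it by $r$, and refine by the tensor product of the Leray filtrations, which has at most $rk$ steps. The resulting filtration has at most $L(k)$ steps, and $\bU$ acts trivially on its associated graded. Both claims follow.
\end{proof}

Note that the bound does not depend on the genus of $S$.

\begin{lemma}\label{lem:cylinder}
If $C$ is a framed homology cylinder over $S$, then $T_C\colon\cD^k_S\to\cD^k_S$ is the equivalence induced by an element of $\bU$.
\end{lemma}
\begin{proof}
There are two embeddings of $U_j\setminus S$ into $U_j\cup C$. The first, $a$, is the inclusion of $U_j$. The second, $b$, agrees with $a$ on the disks and sends the collar to a collar of the free end of $C$. They induce the same isomorphism on homology.

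The embedding $b$ defines a morphism in $\Mfld_S$, and it induces an equivalence $F_{U_j}\to F_{U_j\cup C}=T_CF_{U_j}$. Hence $T_C$ preserves each representable presheaf, and it is induced by an $A_\infty$-functor $\cA\to\cA$ that fixes the objects. On $H_*(\Conf_i(U_j\setminus S))$ this functor acts by $b_*^{-1}a_*$, which is the identity on the associated graded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
It suffices to treat a single move, along a surface $S$ with gluing map $f$. The framed mapping cylinders of elements of the Torelli group of $S$ form a group. It surjects onto the Torelli group by Lemma \ref{lem:framing}. So $f$ lifts to a framed cylinder $C$ in the $L(k)$-th term of its lower central series. Lemmas \ref{lem:nilpotent} and \ref{lem:cylinder} show that $T_C$ is equivalent to the identity. Since $M'$ is obtained by inserting $C$ along $S$, the claim follows from \eqref{equ:gluing}.
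\end{proof}

If $M\in\cH$, then $p(C)=0$ in this proof, because $p$ is additive and $C$ is a product of commutators. So the new framing is again canonical, and we have shown:
\begin{equation}\label{equ:Yinv}
 \text{if $X,X'\in\cH$ are $Y_{L(k)}$-equivalent, then $F_X\simeq_kF_{X'}$.}
\end{equation}
It remains to deal with torsion in $\cG_n$ and with the limit over $k$.

\begin{prop}\label{prop:if}
If $X,X'\in\cH$ agree on all rational finite type invariants, then $F_X\simeq F_{X'}$.
\end{prop}
\begin{proof}
For any $X\in\cH$, a thickening of $P$ in the collar maps to $X$ by a homology equivalence. So $F_{U_0}\to F_X$ is surjective on homology, and the dimension of $H_*(F_X(U_j))$ does not depend on $X$. It follows that every unital morphism between the presheaves of two elements of $\cH$ is an equivalence, in any $\cD^k_\Sigma$.

Fix a finite $k$. By Theorem \ref{thm:GH} there are $E\in\cH$ and $a\geq1$ with $X'=XE$ and $E^a=1$ in $\cG_{L(k)}$. Put $T=T_{C_E}$. By \eqref{equ:Yinv} we have $F_{X'}\simeq_kTF_X$, and
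\begin{equation}\label{equ:periodic}
 T^mF_X\simeq_kF_X
\end{equation}
for all positive multiples $m$ of $a$.

Represent $F_X$ by a minimal $\cA$-module, which is finite dimensional, and $T$ by $\alpha\in\bU$. Then $T^mF_X$ is the restriction of $F_X$ along $\alpha^{-m}$. A degree zero morphism between two such modules has only finitely many components, for reasons of degree. So the existence of a unital morphism $T^mF_X\to F_X$ amounts to the solvability of a finite linear system whose coefficients are polynomial in $m$. Such a system is solvable either for finitely many $m$ or for all but finitely many $m$. Hence \eqref{equ:periodic} holds for all large $m$. Applying it to two consecutive values gives $TF_X\simeq_kF_X$, and so $F_{X'}\simeq_kF_X$.

The homotopy classes of unital morphisms $F_X\to F_{X'}$ in $\cD^k_\Sigma$ thus form a tower of non-empty finite dimensional affine spaces. Its inverse limit is non-empty, by the Mittag-Leffler condition. By the Milnor sequence, a point of this limit comes from a unital morphism in $\cD^\infty_\Sigma$.
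\end{proof}

\section{The partition function of a homology ball}\label{sec:partition}
In this section we extend scalars to $\R$ and use smooth singular chains. Presheaves are modeled by dg modules over $C_*(\cC)$.

Let $M\in\Mfld_{S^2}$ be a homology ball. On $\partial\FM_M(2)$ the direction from the first point to the second is defined. A \emph{propagator} is a closed antisymmetric 2-form $\omega$ on $\FM_M(2)$ whose restriction to the boundary is the pullback of the round form of volume one on $S^2$. For a graph $\Gamma$ on $\{1,\dots,j\}$ without loops, let $\omega_\Gamma$ be the product of the pullbacks of $\omega$ to $\FM_M(j)$, one for each edge. Put
\[
 z_n(M)=c_n\sum_\Gamma\Big(\int_{\FM_M(2n)}\omega_\Gamma\Big)[\Gamma].
\]
The sum is over the labeled trivalent graphs with $2n$ vertices, $[\Gamma]$ is the class modulo the AS and IHX relations, and $c_n\neq0$ is a normalizing constant.

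\begin{thm}[Kuperberg--Thurston \cite{KT}, see also \cite{Lescop}]\label{thm:KT}
Propagators exist, and $z_n(M)$ does not depend on the choice. Two homology balls with $p_1=0$ have the same $z_1,\dots,z_n$ if and only if they agree on all rational finite type invariants of degree $\leq2n$.
\end{thm}

We will show the following.

\begin{prop}\label{prop:z}
If $M$ and $M'$ are framed homology balls with $F_M\simeq_{6n}F_{M'}$, then $z_n(M)=z_n(M')$.
\end{prop}

\subsection{Fundamental chains}
By induction on $|A|\geq2$, choose equivariant fundamental chains $\mu_A$ of $\FM(A)$ whose boundary is the sum of the products of the chains already chosen on the faces. For a presheaf $F$ and $J\geq2$ put
\[
 Z_J(F)=\bigoplus_{j=0}^J\big(F(j)\otimes\mathrm{sgn}\big)^{S_j},
\]
where an element of degree $d$ in $F(j)$ is given the degree $d-3j$. The differential is
\[
 (Dx)_j=\partial x_j-\sum_{|A|\geq2}\pm\, x_{j/A}\circ\mu_A-\sum_{|A|\geq1}\pm\,\mu_{A\sqcup*}\circ x_{j\setminus A},
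\]
with the signs of the oriented faces \eqref{equ:faces}. The formula for $\partial\mu_A$ gives $D^2=0$. The finite filtration by $j$ shows that $Z_J$ preserves equivalences and colimits.

In the same inductive way, choose fundamental chains $\varphi_j$ of the spaces $\FM_M(j)$, starting with $\varphi_0=1$. They form a cycle $\varphi\in Z_J(F_M)$ of degree zero.

\begin{lemma}\label{lem:chains}
The map $x\mapsto x_0$ identifies $H_0(Z_J(F_M))$ with $\R$. The homology vanishes in all other degrees $\geq-3$.
\end{lemma}
\begin{proof}
For $j\geq1$ the space $\FM_M(j)$ has the homology of $\Conf_j(\R^3)$, which vanishes above degree $2j-2$. It contributes to $Z_J$ only in degrees $\leq-j-2$. The only contribution in degree $-3$ is the class of a point for $j=1$. Its differential has a component in $H_2(\FM_M(2))=\R$ that is a sum of three spheres: the two points collide, the first escapes, or the second escapes. The integral of $\omega$ over each of them is $\pm1$. So the sum is not zero.
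\end{proof}

\subsection{The graphical presheaf}
Consider the polynomials of degree $\leq m$ in variables $e_{pq}=-e_{qp}$, for $1\leq p,q\leq j$. Monomials are graphs on $\{1,\dots,j\}$. Let $\Gra^m(j)$ be the dual space, with zero differential and with the dual of a graph with $i$ edges in degree $2i$.

We make $\Gra^m$ a presheaf. Consider the component of $\cC(j,l)$ indexed by $f$, and a graph $\Gamma$ on $\{1,\dots,j\}$. The edges $pq$ for which $f(p)$, $f(q)$ and $*$ are pairwise distinct define a graph $f_*\Gamma$ on $\{1,\dots,l\}$. Each other edge defines a map from the component to $S^2$. If $f(p)=f(q)=a$, this is the direction from $p$ to $q$ in $c_a$. Otherwise exactly one endpoint lies in $f^{-1}(*)$, and we take the direction in $c_*$ with the other endpoint replaced by $*$. Let $\eta_\Gamma$ be the product of the pullbacks of the round form under these maps. A chain $c$ on the component acts by
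\[
 (\xi\cdot c)(\Gamma)=\xi(f_*\Gamma)\int_c\eta_\Gamma .
\]
By the boundary condition on a propagator, the formula $x\mapsto(\Gamma\mapsto\int_x\omega_\Gamma)$ defines a morphism of presheaves $\omega_*\colon F_M\to\Gra^m$.

\begin{lemma}\label{lem:propagator}
Let $k\geq2m$. The mapping complex $\Hom(F_M,\Gra^m)$ in $\cD^k_{S^2}$ has no homology in positive degrees, and evaluation in arity zero identifies its $H_0$ with $\R$.
\end{lemma}
\begin{proof}
Let $t(j)=\R[j_+]/\R[*]$, a covariant functor on finite pointed sets. Filter $\Gra^m$ by degree. On the quotient in degree $2i$, chains of positive degree act by zero. This quotient is the dual of $\mathrm{Sym}^i(\Lambda^2t)$, and so it is a summand of the dual of $t^{\otimes2i}$.

For $U\in\cU_k(M)$, the components of $U/\partial M$ are contractible. The Yoneda lemma therefore gives
\[
 \Hom\big(F_U,(t^{\otimes r})^*\big)\simeq\tilde C^*\big((U/\partial M)^{\wedge r}\big).
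\]
This is natural in $U$, as both sides are concentrated in degree zero. For $s\leq k$ the argument for \eqref{equ:descent} shows that $(M/\partial M)^s$ is the colimit of the $(U/\partial M)^s$. The smash power is the total cofiber of a cube of such products. Hence, for $r\leq k$,
\[
 \Hom\big(F_M,(t^{\otimes r})^*\big)\simeq\tilde C^*\big((M/\partial M)^{\wedge r}\big).
\]
Since $M/\partial M$ is a homology 3-sphere, this complex has homology only in degree $-3r$. So the quotient of $\Gra^m$ in degree $2i$ contributes only in degree $2i-6i=-4i$. For $i=0$ it contributes $\R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:z}]
For $\xi\in Z_{2n}(\Gra^{3n})$ of degree zero, put $\zeta(\xi)=c_n\sum_\Gamma\xi_{2n}(\Gamma)[\Gamma]$. We check that $\zeta$ vanishes on boundaries. This is the usual analysis of faces \cite{Kon}.
\begin{itemize}
\item A collision of two points contributes only if they are joined by exactly one edge. These terms cancel by the IHX relation.
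\item A collision of a set $A$ with $|A|\geq3$ contributes a multiple of $\int_{\FM(A)}\eta_\Gamma$. This requires a subgraph on $A$ with $(3|A|-4)/2$ edges and no multiple edges. Such a subgraph has a vertex of valence $\leq2$. For valence $\leq1$ the integral vanishes for reasons of dimension. For valence two it vanishes by the reflection of this vertex in the midpoint of its neighbors.
\item If a set $A$ escapes, then $\eta_\Gamma$ has degree at least $3|A|$, while $\FM(A\sqcup*)$ has dimension $3|A|-1$.
\end{itemize}
So $\zeta$ is defined on $H_0(Z_{2n}(\Gra^{3n}))$, and by construction
\begin{equation}\label{equ:z}
 z_n(M)=\zeta(\omega_*[\varphi]).
\end{equation}
By Lemmas \ref{lem:chains} and \ref{lem:propagator}, the class $[\varphi]$ and the homotopy class of $\omega_*$ are each characterized by being $1$ in arity zero. Both are therefore preserved by a unital equivalence in $\cD^{6n}_{S^2}$.
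\end{proof}

\section{String links}\label{sec:links}
We regard $W$, with $\Sigma$ removed, as an object of $\Mfld_{S^2}$. The components of $\Emb(W,D^3)$ are the framed string links whose framings have the same parity as those of the standard lines. Any two of them are related by crossing changes. An embedding $e$ induces a morphism $\iota_e\colon F_W\to F_{D^3}$.

\begin{prop}\label{prop:links}
If $\iota_e$ and $\iota_{e'}$ are homotopic in $\cD^{2n+1}_{S^2}$, then $e$ and $e'$ agree on all rational Vassiliev invariants of order $\leq n$.
\end{prop}
\begin{proof}
Let $A_n$ be the real vector space of chord diagrams with $n$ chords on $g$ strands, modulo the four term relation. We construct a linear map
\[
 \lambda_n\colon H_0\Hom(F_W,F_{D^3})\to A_n
\]
such that $e\mapsto\lambda_n(\iota_e)$ has order $n$ and sends a singular link with $n$ double points to its chord diagram. The symbol of any invariant of order $n$ is a linear form on $A_n$. So, by induction on $n$, every such invariant is a linear combination of a constant and components of $\lambda_1,\dots,\lambda_n$, and the proposition follows. We use real semi-algebraic chains \cite{HLTV}.

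\smallskip
\emph{Step 1: configurations on the lines.}
For $j=(j_1,\dots,j_g)$ put $|j|=\sum j_i$. Let $\Lambda_j$ be the fundamental chain of the closure in $\FM_W(|j|)$ of the configurations with $j_i$ points on $\ell_i$, in increasing order. Since the $2g$ directions $\pm v_i$ are distinct, escaping points collide only if they lie on the same half-line. Hence $\partial\Lambda_j$ is a sum of composites of smaller chains $\Lambda_{j'}$ with \emph{structure chains} of two kinds:
\begin{enumerate}
\item[(a)] the configurations in $\FM(A)$ that lie, in a given order, on a line of direction $v_i$;
\item[(b)] the configurations in $\FM(A\sqcup*)$ that lie, in given orders, on the half-lines issuing from $*$ in the directions $\pm v_i$.
\end{enumerate}
These have dimensions $|A|-2$ and $|A|-1$. Their boundaries are again sums of composites of structure chains. As in section \ref{sec:partition}, they define a differential on
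\[
 Y(F)=\bigoplus_{|j|\leq2n+1}F(|j|),
\]
where the degrees in the summand $j$ are lowered by $|j|$. The chains $\Lambda_j$ form a cycle $\Lambda\in Y(F_W)$ of degree zero. The functor $Y$ preserves equivalences, so a morphism $\iota\colon F_W\to F_{D^3}$ gives a class $\iota_*[\Lambda]\in H_0(Y(F_{D^3}))$.

\smallskip
\emph{Step 2: projection to chord diagrams.}
We use the formality theorem of Kontsevich \cite{K2} and Lambrechts--Voli\'c \cite{LV}, in the following form. Let $\Graphs(j)$ be the dual of the complex of graphs with $j$ external vertices, with internal vertices of valence $\geq3$, and without components that are entirely internal. Fiber integration assigns to a graph with $a$ edges and $b$ internal vertices a form of degree $2a-3b$ on $\FM(j)$. This defines a quasi-isomorphism of operads $C_*(\FM)\to\Graphs$, including arity zero. The differential and the compositions of $\Graphs$ respect the grading by the weight $a-b$. The homology of the part of weight $n$ is $H_{2n}(\FM(j))$.

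We claim that the structure chains of positive dimension map to zero in $\Graphs$. Consider a graph with at least one edge, and let $A'\subset A$ be the set of its non-isolated external vertices other than $*$. Counting half-edges shows that its form has degree at least $\max(|A'|,1)$. This form is pulled back from $\FM(A')$ or $\FM(A'\sqcup*)$. There the image of the structure chain has dimension at most $\max(|A'|-1,0)$. So the integral vanishes.

Consequently the differential of $Y(\Graphs)$ preserves the weight. We compose $Y(F_{D^3})\to Y(\Graphs)$ with the projection onto weight $n$. The homology of the target in degree zero is the cohomology in total degree $2n$ of the $g$-fold cosimplicial vector space $j\mapsto H_{2n}(\FM(|j|))$. Its cofaces double a point or add a point at infinity, and its codegeneracies forget a point.

The normalized complex is spanned by the Poisson monomials with $n$ brackets in which every variable occurs inside a bracket. It vanishes for $|j|>2n$. For $|j|=2n$ it has a basis indexed by chord diagrams. Namely, to the diagram $D$ with chords $p_iq_i$ we assign
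\[
 [D]=\mathrm{sgn}(p_1q_1\cdots p_nq_n)\,[x_{p_1},x_{q_1}]\cdots[x_{p_n},x_{q_n}].
\]
For $|j|=2n-1$ a monomial has one factor $[[x_p,x_q],x_r]$, and its other factors are simple brackets. Its coboundary has four terms, obtained by doubling $p$ or $q$. In these terms the chord from $r$ ends just before or just after an end of the chord $pq$, and the two cases have opposite signs. This is the four term relation. So the cohomology in question is $A_n$. We define $\lambda_n(\iota)$ to be the image of $\iota_*[\Lambda]$.

\smallskip
\emph{Step 3: singular links.}
A singular link with $r$ double points gives a family of framed immersions $e_t\colon W\to D^3$, for $t\in[-1,1]^r$. As $t_i$ goes from $-1$ to $1$, one piece of tube passes through another inside a small ball. The resolutions are the $e_t$ with $t\in\{\pm1\}^r$. Put $\delta=\sum_t t_1\cdots t_r\,\iota_{e_t}$, summed over the resolutions.

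Choose $2r$ disjoint closed segments of the tubes, two for each double point, that contain all self-intersections. For a set $I$ of segments, let $W_I$ be their complement in $W$. Let $Q_I$ be the set of those $t$ for which $t_i=\pm1$ whenever neither segment of the $i$-th double point belongs to $I$. We obtain compatible maps $Q_I\to\Emb(W_I,D^3)$. The cube $I\mapsto C_*(Q_I)$ is a tensor product of $r$ squares, each with total fiber $\tilde C_*(\{\pm1\})$. So $\delta$ lifts to the total fiber of $I\mapsto\Hom(F_{W_I},F_{D^3})$. In other words, it factors as
\[
 F_W\to N\to F_{D^3},
\]
where $N$ is the total cofiber of $I\mapsto F_{W_I}$.

The complex $N(i)$ computes the homology of $\Conf_i(W)$ relative to the configurations that miss some segment. It is acyclic for $i<2r$. For $r=n+1$ this gives $Y(N)\simeq0$, and hence $\lambda_n(\delta)=0$.

Now let $r=n$, and let $D$ be the chord diagram. Then $\delta_*[\Lambda]$ is represented by a cycle without components in $|j|<2n$. Among the $\Lambda_j$ with $|j|=2n$, only one is non-zero in $H_{2n}(N(2n))$. It is the class of the cube in which one point runs through each segment. The map $N\to F_{D^3}$ sends this class to a product of $n$ spheres
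\[
 \partial\big([0,1]\times[0,1]\times[-1,1]\big),
\]
with the two positions and $t_i$ as coordinates. The spheres lie in disjoint balls. On each, the direction between the two points has degree $\pm1$, with a sign fixed by the convention for positive crossings. Sorting the coordinates of the cube into pairs produces the sign in $[D]$. So $\lambda_n(\delta)=D$, up to a sign depending only on $n$, which we absorb into $\lambda_n$.
\end{proof}

\begin{cor}\label{cor:classical}
If $X,X'\in\cH$ are classical and $F_X\simeq_{2n+1}F_{X'}$, then the corresponding string links agree on all rational Vassiliev invariants of order $\leq n$.
\end{cor}
\begin{proof}
Since $p_1=0$, both $\hat X$ and $\hat X'$ are isomorphic to $D^3$ in $\Mfld_{S^2}$. This gives embeddings $e,e'\colon W\to D^3$. Applying $T_W$ to a unital equivalence, we get a unital automorphism $\phi$ of $F_{D^3}$ with $\phi\iota_e\simeq\iota_{e'}$. The image of $e$ misses a ball, whose complement is a collar. So $\iota_e$ factors through $F_{U_0}\to F_{D^3}$. As $\phi$ is unital, it follows that $\phi\iota_e\simeq\iota_e$. Now apply Proposition \ref{prop:links}.
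\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:proof}
One implication is Proposition \ref{prop:if}. For the other, suppose that $F_X\simeq F_{X'}$. Fix $n\geq1$, and put $k=6n$ and $N=L(k)\geq n$. Choose $E\in\cH$ with $EX=X'$ in $\cG_N$. By Theorem \ref{thm:GH} it suffices to show that $E$ has finite order in $\cG_n$.

By \eqref{equ:Yinv} we have
\[
 T_{C_X}F_E\simeq_kF_{X'}\simeq F_X\simeq T_{C_X}F_H .
\]
The functor $T_{C_X}$ is an equivalence by Lemma \ref{lem:cylinder}, so $F_E\simeq_kF_H$. This says that $T_{C_E}$ fixes $F_H$, and hence $F_{E^a}\simeq_kF_H$ for all $a\geq1$. By \eqref{equ:power} we may choose $a$ so that $E^a=E_1\#M$ in $\cG_N$, with $E_1$ classical and $M$ a homology sphere. Then
\begin{equation}\label{equ:trivial}
 F_{E_1\#M}\simeq_kF_H .
\end{equation}

Let $M^\circ$ be the canonically framed homology ball obtained from $M$. Applying $T_W$ to \eqref{equ:trivial} gives $F_{M^\circ}\simeq_kF_{D^3}$. By Proposition \ref{prop:z} and Theorem \ref{thm:KT}, the manifolds $M^\circ$ and $D^3$ agree on all rational finite type invariants of degree $\leq2n$. By Theorem \ref{thm:GH} in genus zero, $M$ has finite order modulo $Y_n$-equivalence.

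The manifold $E_1\#M$ arises from $E_1$ by replacing a ball with $M^\circ$. So \eqref{equ:gluing} gives $F_{E_1}\simeq_kF_{E_1\#M}\simeq_kF_H$. By Corollary \ref{cor:classical}, the string link of $E_1$ agrees with the trivial one on all rational Vassiliev invariants of order $\leq n$. By Theorem \ref{thm:GH}(2), $E_1$ has finite order in $\cG_n$.

Since $M$ is central, $E^a=E_1\#M$ has finite order in $\cG_n$, and so does $E$.
\hfill\qed

\begin{rem}
An equivalence of rational Hopf models gives an equivalence of the underlying presheaves of complexes. So the ``only if'' statements also hold for the rational homotopy types of the configuration space modules. The ``if'' statements are proved here only for the presheaves of complexes, which is what factorization homology uses.
\end{rem}

\section{An application: Closed manifolds and knots}\label{sec:application}
Fix a framing of $S^3$ that extends the one on $D^3$, and let $B$ be the complementary ball. For a closed connected framed 3-manifold $M$, the space of framed embeddings $B\to M$ is equivalent to $M$. So the complement $M^\circ\in\Mfld_{S^2}$ is well defined up to isomorphism. We call the framing of a homology sphere $M$ \emph{canonical} if $p_1(M^\circ)=0$.

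\begin{proof}[Proof of Theorem \ref{thm:closed}]
If $M$ and $M'$ have the same rational finite type invariants, then $F_{M^\circ}\simeq F_{M'^\circ}$ by Theorem \ref{thm:main}. Applying $T_B$ gives $F_M\simeq F_{M'}$.

Conversely, we show that $F_M$ determines $z_n(M^\circ)$. For $U\in\Disk_{S^2}$, the manifold $U\cup B$ is a disjoint union of open balls. So $F_M$ determines the presheaf
\[
 \tilde F(U)=F_M(U\cup B)\otimes\R
\]
on $\Disk_{S^2}$. Restricting embeddings to $B$ gives a fibration over a space equivalent to $M$, with fiber $\Emb(U,M^\circ)$. Hence $\tilde F$ is the colimit of a local system of presheaves on $M$ with fiber $F_{M^\circ}\otimes\R$.

It follows that $Z_{2n}(\tilde F)$ is the colimit over $M$ of a local system with fiber $Z_{2n}(F_{M^\circ})$. Likewise, $\Hom(\tilde F,\Gra^{3n})$ is the limit of a local system with fiber $\Hom(F_{M^\circ},\Gra^{3n})$. In both cases the monodromy is trivial on $H_0$, which is detected in arity zero. Since $M$ is connected and has dimension three, Lemmas \ref{lem:chains} and \ref{lem:propagator} show that the inclusion of the fiber induces isomorphisms
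\[
 H_0(Z_{2n}(F_{M^\circ}))\cong H_0(Z_{2n}(\tilde F)),\qquad
 H_0\Hom(\tilde F,\Gra^{3n})\cong H_0\Hom(F_{M^\circ},\Gra^{3n}).
\]
All four spaces are one-dimensional. Choose any $x\in H_0(Z_{2n}(\tilde F))$ and any $\psi\colon\tilde F\to\Gra^{3n}$ such that $\psi_*x$ is $1$ in arity zero. Then $z_n(M^\circ)=\zeta(\psi_*x)$ by \eqref{equ:z}. The right hand side depends only on $F_M$, and Theorem \ref{thm:KT} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
The knot exteriors are the classical elements of $\cH$ for $g=1$. If $F_X\simeq F_{X'}$, then the knots have the same rational Vassiliev invariants by Corollary \ref{cor:classical}. Conversely, suppose that these invariants agree. By Theorem \ref{thm:GH}(2), $X$ and $X'$ differ by an element of finite order in every $\cG_n$. So they agree on all rational finite type invariants, and Proposition \ref{prop:if} applies.
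\end{proof}

\end{document}
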